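# Steinberg's restriction theorem for reductive target groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma=H^F$ be a finite group of Lie type, with $H$ simply connected. We prove that every completely reducible homomorphism from $\Gamma$ to a connected reductive group in the defining characteristic extends to $H$. There is no restriction on the prime, the field or the types. As a consequence, the maximal subgroups of finite exceptional groups whose socle is of Lie type in the defining characteristic are exactly the known ones. This also completes the classification of the maximal subgroups of $E_7(2^a)$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$ and $H\ne1$ a simply connected semisimple group over $k$. Let $F$ be a Steinberg endomorphism of $H$, meaning that some power of $F$ is a Frobenius map, and put $\Gamma=H^F$. The Suzuki and Ree groups are included.

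Steinberg [St1] proved that every irreducible representation $\Gamma\to \mathrm{GL}_n(k)$ extends to $H$. The *morphism extension problem* asks for the same statement with other groups in place of $\mathrm{GL}_n$; see [ST] and the questions that open Craven's memoir [Cr2].

A subgroup of a connected reductive group $G$ is *$G$-irreducible* if it lies in no proper parabolic subgroup. It is *$G$-completely reducible* if, whenever it lies in a parabolic subgroup, it lies in a Levi factor of that subgroup. We use the same terms for a homomorphism with such an image.

### Results

**Theorem A.** *Let $G$ be a connected reductive group over $k$. Every $G$-completely reducible homomorphism $\rho:\Gamma\to G$ extends to a homomorphism of algebraic groups $H\to G$.*

In the irreducible case there is a canonical extension. For $G\subset\mathrm{SL}(V)$ and a cocharacter $\lambda$ of $G$, let $\|\lambda\|^2$ be the sum of the squares of its weights on $V$. Let $x_*$ be the strictly dominant real cocharacter of $H$ defined in §2. If $H$ is simple, $\|\phi\circ x_*\|^2$ is a fixed multiple of the Dynkin index of $\phi:H\to\mathrm{SL}(V)$.

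**Theorem B.** *Let $G\subset \mathrm{SL}(V)$ be semisimple and $\rho:\Gamma\to G$ be $G$-irreducible. Then $\rho$ extends to $H$, and exactly one extension $\phi$ minimizes $\|\phi\circ x_*\|$. For this extension, the group scheme $\phi(\ker F)$ lies in no proper parabolic subgroup of $G$.*

Let $H_0$ be simple and simply connected. Up to conjugacy, a Steinberg endomorphism of $H_0$ is $F_0=\varphi^f\tau$. Here $\tau$ is a pinned graph automorphism, and $\varphi$ is the $p$-Frobenius map, or the special isogeny in types $B_2,F_4$ for $p=2$ and $G_2$ for $p=3$. Put
$$H=H_0^f,\qquad F(h_1,\dots,h_f)=(\varphi\tau h_f,\varphi h_1,\dots,\varphi h_{f-1}).\tag{1.1}$$
Then $\gamma\mapsto(\gamma,\varphi\gamma,\dots,\varphi^{f-1}\gamma)$ identifies $H_0^{F_0}$ with $H^F$. So Theorem B contains a tensor product theorem.

**Corollary C.** *For $G$ semisimple, every $G$-irreducible $\rho:H_0^{F_0}\to G$ has the form*
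$$\rho(\gamma)=\phi_1(\gamma)\,\phi_2(\varphi\gamma)\cdots\phi_f(\varphi^{f-1}\gamma),$$
*where the $\phi_i:H_0\to G$ are algebraic homomorphisms with commuting images, and no proper parabolic subgroup contains all the $\phi_i(\ker\varphi)$.*

Let $\mathrm{Aut}^+(G)$ be generated by the inner, graph and field automorphisms of a simple group $G$. Following Craven, a finite subgroup $S$ is *strongly imprimitive* if it lies in a proper closed positive-dimensional subgroup that is stable under $N_{\mathrm{Aut}^+(G)}(S)$. The next theorem proves [Cr1, Conjecture 3.3], which was suggested in [ST].

**Theorem D.** *Let $G$ be an adjoint simple group of exceptional type over $\overline{\mathbb F}_p$. Every finite simple subgroup of Lie type in characteristic $p$, not of the same type as $G$, is strongly imprimitive.*

**Corollary E.** *Let $\bar G$ be a finite almost simple exceptional group of Lie type in characteristic $p$.*

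1. *An almost simple maximal subgroup of $\bar G$ with socle of Lie type in characteristic $p$ either has the same type as $\bar G$, or is the normalizer of the fixed points of a proper positive-dimensional subgroup of the algebraic group. Such subgroups are known* [LS3, CST].
2. *If the socle of $\bar G$ is $E_7(2^a)$, every maximal subgroup not containing the socle appears in* [Cr3, Theorem 1.1(i),(ii)].

### Previous results

Seitz [Se] and Seitz–Testerman [ST] treated classical targets, and exceptional targets for large $p$ ($p>113$ suffices). Liebeck and Seitz [LS2] proved tensor product theorems in good characteristic.

For exceptional $G$ in arbitrary characteristic, positive-dimensional overgroups of a subgroup $X(r)$ were found when $X$ has large rank [LST], and for most $r>9$ [LS1]. For $\mathrm{PSL}_2(r)<E_8$, the latter result requires $r>2624$ when $r$ is odd.

Craven's computer-assisted memoirs [Cr1, Cr2], together with [BT], proved Theorem D for $F_4$ and $E_6$. They left the following cases.

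- In $E_7$: $\mathrm{PSL}_2(7)$, $\mathrm{PSL}_2(8)$ and $\mathrm{PSL}_2(25)$. The last was settled in [Cr3].
- In $E_8$: the family $\mathrm{PSL}_2(r)$, and the eight groups $\mathrm{PSL}_3(3)$, $\mathrm{PSL}_3(4)$, $\mathrm{PSU}_3(3)$, $\mathrm{PSU}_3(4)$, $\mathrm{PSU}_3(8)$, $\mathrm{PSU}_4(2)$, $\mathrm{Sp}_4(2)'$ and ${}^2B_2(8)$.

Craven has announced further work on $E_8$, which I have not seen. The proofs of Theorems A and B use none of these results and involve no case analysis.

### Method

Through the Lang map, $\rho$ defines a $G$-bundle on $H$. We extend it to a degeneration of $H$, using an optimal cocharacter in the spirit of Kempf [Ke] and Ramanan–Ramanathan [RR]. Irreducibility of $\rho$ makes this bundle and all its Frobenius pullbacks semistable.

The main step, in §5, shows that Frobenius pullback does not decrease the second Chern character. It is modelled on the degree estimates that follow from Griffiths transversality. Langer's boundedness theorem [La] then applies to the pullbacks, and we deduce that the bundle is trivial. The action of $H$ on its sections is the extension.

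In §§2–6, $G\subset\mathrm{SL}(V)$ is semisimple and $\rho$ is $G$-irreducible. An open set is *big* if its complement has codimension at least two. For graded modules, $M(a)_j=M_{a+j}$.

## 2. An optimal cocharacter

Fix an $F$-stable maximal torus $T$ and $F$-stable opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Choose $\delta\ge1$ and a real number $q>1$ such that $F^\delta$ is the Frobenius map of an $\mathbb F_{q^\delta}$-structure in which $T$ is split.

The map $F$ acts on $Y=X_*(T)$, with $F^\delta=q^\delta$, and preserves the open dominant chamber $Y^+\subset Y_{\mathbb R}$. Let $x_*$ be the average of the sum of the positive coroots over the finite group generated by $q^{-1}F$. Then $x_*\in Y^+$ and $Fx_*=qx_*$.

Let $U_F$ be the scheme-theoretic kernel of $F$ on $U$. A function $b\in k[U]$ has *weight* $\nu$ if $b(tut^{-1})=\nu(t)b(u)$. Choose weight vectors $b_0=1$ and $b_m$, $m\in I$, whose restrictions form a basis of $k[U_F]$. For $m\in I$, the weight $\nu_m$ of $b_m$ is a nonempty sum of positive roots.

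**Lemma 2.1.** *The $b_m$ also restrict to a basis of $k[U^F]$. The restriction to $U^F$ of a function of weight $\nu$ involves only those $b_m$ with $\langle\nu_m,x_*\rangle\le\langle\nu,x_*\rangle$.*

*Proof.* Take $\chi\in Y$ such that $\chi$ and $\psi=F\chi-\chi$ lie in $Y^+$. The equation $F(u)=\psi(s)u\psi(s)^{-1}$ defines a closed subscheme of $U\times\mathbb A^1$. Its fibre is $U_F$ at $s=0$, and $\chi(s)U^F\chi(s)^{-1}$ at $s\neq0$. It is a one-dimensional complete intersection with finite fibres, so $s$ is not a zero divisor on it.

Its coordinate ring is positively graded by $\chi$-weight, with $\deg s=1$. By Nakayama's lemma it is free over $k[s]$ on the $b_m$. Setting $s=1$ proves the lemma with $\chi$ in place of $x_*$. Now let the ray of $\chi$ tend to that of $x_*$. ∎

We can therefore write
$$\rho(u)=1+\sum_{m\in I}b_m(u)\,e_m\qquad(u\in U^F),\qquad e_m\in\mathrm{End}\,V.$$

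A *real cocharacter* of $G$ is an element $\lambda\in X_*(T')_{\mathbb R}$ for some maximal torus $T'$. We identify it with the real grading it defines on $V$. The stabilizer of the filtration $(V_{\lambda\ge a})_a$ is a parabolic subgroup $P_\lambda$, and the stabilizer of the grading is a Levi factor $L_\lambda$. The $P_\lambda$-conjugates of $\lambda$ are called *equivalent* to $\lambda$. On $X_*(T')_{\mathbb R}$, the norm comes from a rational inner product $(\ ,\ )$.

Call $\lambda$ *admissible* if, for each $m\in I$, all $\lambda$-weights of $e_m$ are at least $\langle\nu_m,x_*\rangle$. This depends only on the equivalence class of $\lambda$.

**Lemma 2.2.**

(a) *There is an admissible $\lambda_*$ of least norm. It is unique up to equivalence, and $\rho(T^F)\subset P_{\lambda_*}$.*

(b) *If $\phi:H\to G$ extends $\rho$, then $\phi\circ x_*$ is admissible.*

*Proof.* (a) The $p$-group $\rho(U^F)$ lies in the unipotent radical of a Borel subgroup of $G$. Each $e_m$ is a linear combination of the $\rho(u)-1$. So a large strictly dominant cocharacter is admissible.

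In each maximal torus the admissible elements form a closed convex polyhedron. Up to conjugation only finitely many polyhedra occur, so the minimum is attained. Any two parabolic subgroups share a maximal torus, so two minimizers are equivalent to minimizers in one torus. These coincide by strict convexity.

For $t\in T^F$ we have $\rho(t)e_m\rho(t)^{-1}=\nu_m(t)e_m$. By uniqueness, $\rho(t)$ normalizes $P_{\lambda_*}$, and hence lies in it.

(b) The component of $\phi|_U$ in the $\nu$-weight space of $\mathrm{End}\,V$ has matrix entries of weight $\nu$. Apply Lemma 2.1. ∎

Fix $\lambda_*\in X_*(T_G)_{\mathbb R}$, and put $P=P_{\lambda_*}$ and $L=L_{\lambda_*}$. Let $\bar e_m$ be the component of $e_m$ of $\lambda_*$-weight exactly $\langle\nu_m,x_*\rangle$.

Since $q$ may be irrational, we need to perturb $x_*$. Let $Y_0$ be the smallest rationally defined subspace of $Y_{\mathbb R}$ containing $x_*$. It is $F$-stable, and it is a line if $q$ is rational. By minimality:

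$(*)$ *A rational linear form on $Y_0$ that vanishes at $x_*$ is zero.*

**Lemma 2.3.** *There are a rational linear map $\Lambda:Y_0\to X_*(T_G)_{\mathbb R}$ with $\Lambda x_*=\lambda_*$, and an $F$-stable open cone $\mathcal C$ of $Y_0$ with $x_*\in\mathcal C\subset Y^+$, such that for all $x\in\mathcal C$:*

(a) *$P_{\Lambda x}=P$ and $L_{\Lambda x}=L$;*

(b) *$\bar e_m$ has $\Lambda x$-weight $\langle\nu_m,x\rangle$, and all weights of $e_m-\bar e_m$ are larger;*

(c) *$(\Lambda x,\xi)\ge0$ for every cocharacter $\xi$ of $L$ for which all weights of all the $\bar e_m$ are nonnegative.*

*Proof.* The admissible polyhedron of $T_G$ is given by the inequalities $\langle\beta,\lambda\rangle\ge\langle\nu_m,x_*\rangle$, where $\beta$ runs over the $T_G$-weights of $e_m$. The point $\lambda_*$ is the shortest solution of the linear system formed by those that are equalities at $\lambda_*$. The shortest solution of a rational system is a rational linear function of its right side. This gives $\Lambda$.

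At $x=x_*$, (a) and (b) are clear. For $\xi$ as in (c), $\lambda_*+\epsilon\xi$ is admissible for small $\epsilon>0$, so $(\lambda_*,\xi)\ge0$.

After conjugation into $T_G$ by $L$, the cocharacters $\xi$ in (c) are the lattice points of finitely many rational polyhedral cones. Hence (a)–(c) are sign conditions on finitely many rational linear forms on $Y_0$. By $(*)$ they hold near $x_*$. The neighbourhood can be chosen stable under $q^{-1}F$, which has finite order and fixes $x_*$. ∎

Choose $\chi\in\mathcal C\cap Y$ such that $\psi=F\chi-\chi\in\mathcal C$ and all the $\Lambda F^n\chi$ are integral. Every rational ray of $Y_0$ near $x_*$ contains such a $\chi$, and each $F^n\chi$ has the same properties. Put
$$\lambda_n=\Lambda F^n\chi,\qquad \eta_n=\lambda_{n+1}-\lambda_n=\Lambda F^n\psi,\qquad\lambda=\lambda_0,\quad\eta=\eta_0 .$$

Let $V_j$ and $(\mathrm{End}\,V)_j$ denote $\eta$-weight spaces. Put $n_m=\langle\nu_m,\psi\rangle$ and
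$$\mathcal W=\bigoplus_{m\in I}(\mathrm{End}\,V)_{n_m},\qquad \bar e=(\bar e_m)\in\mathcal W,\qquad \eta^\vee(l)=\prod_j\det(l|V_j)^j\quad(l\in L).$$
The group $L\times T$ acts on $\mathcal W$. Here $L$ acts by conjugation, and $t\in T$ multiplies the $m$-th summand by $\nu_m(t)$.

**Lemma 2.4.** *There are $N\ge1$, $\nu\in X^*(T)$ and $J\in k[\mathcal W]$ with*
$$J(\bar e)\ne0,\qquad J((l,t)\theta)=\eta^\vee(l)^N\nu(t)J(\theta),\qquad\langle\nu,\psi\rangle=N\|\eta\|^2 .$$

*Proof.* Let $L$ act on $k$ by $(\eta^\vee)^{-1}$. Since $\langle\eta^\vee,\xi\rangle=(\eta,\xi)$, Lemma 2.3(c) shows that no cocharacter of $L$ takes $(\bar e,1)\in\mathcal W\oplus k$ to a limit in $\mathcal W\oplus0$. By the Hilbert–Mumford criterion [Ke, Theorem 1.4], the orbit closure of $(\bar e,1)$ misses $\mathcal W\oplus0$.

So some $L$-invariant vanishes on $\mathcal W\oplus0$ but not at $(\bar e,1)$. A suitable coefficient in the last variable, followed by a suitable $T$-weight component, gives $J$. The last equality holds because $\eta(a)\in L$ and $\psi(a)\in T$ act on $\mathcal W$ in the same way. ∎

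## 3. A degeneration of $H$

We use the contraction of Popov and Grosshans [Gr], which is a one-parameter version of Vinberg's monoid.

Let $H\times H$ act on $H$ by $(h_1,h_2)g=h_1gh_2^{-1}$. Define a graded ring $R=\bigoplus R_j\subset k[H][s^{\pm1}]$ by
$$R_j=\{fs^j:\ s^jf(h_1\psi(s)^{-1}h_2^{-1})\text{ is regular on }H\times H\times\mathbb A^1\}.$$
Put
$$K=\{(ut,u^-t):u\in U,\ u^-\in U^-,\ t\in T\},\qquad D=(H\times H)/K.$$
Grade $k[D]$ by the $\mathbb G_m$-action $a\cdot(h_1,h_2)=(h_1\psi(a),h_2)$.

For each fundamental weight $\omega_i$, let $\Delta_i\in k[H]$ be the function with $\Delta_i(u^-tu)=\omega_i(t)$. Put $z_i=\Delta_is^{\langle\omega_i,\psi\rangle}$.

**Proposition 3.1.**

(a) *$R$ is a finitely generated factorial domain, $R_0=k$, and $R_j=0$ for $j<0$. Also $\bar R:=R/sR$ equals $k[D]$, and $D$ is a big open subset of $\operatorname{Spec}\bar R$.*

(b) *$\mathcal X=(H\times\mathbb G_m)\cup D$ is a smooth big open subset of $\operatorname{Spec}R$, and $H^1(\mathcal X,\mathcal O)=0$. The curve $\sigma(s)=(\psi(s)^{-1},s)$ extends to $s=0$, where it meets the base point of $D$.*

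(c) *The $z_i$ are prime in $R$. The map $(u^-,t,u,s)\mapsto(u^-t,u^{-1})\sigma(s)$ identifies $U^-\times T\times U\times\mathbb A^1$ with $\mathcal X^\circ=\{\prod z_i\neq0\}\subset\mathcal X$, and $z_i$ with $\omega_i(t)$. The translates of $\mathcal X^\circ$ cover $\mathcal X$.*

*Proof.* (a) Evaluating the expression in the definition of $R_j$ at $s=0$ embeds $\bar R$ in $k[H\times H]$. The image is right $K$-invariant, because $\psi(s)u\psi(s)^{-1}$ and $\psi(s)^{-1}u^-\psi(s)$ tend to $1$. Thus $\bar R\subset k[D]$.

Now $k[D]=\bigoplus_\mu H^0(\mu^*)\otimes H^0(\mu)$, where $\mu$ runs over the dominant weights and the $\mu$-summand has degree $\langle\mu,\psi\rangle$. The Donkin–Koppinen filtration of $k[H]$ has the same factors, and they can be arranged in any order compatible with dominance [Ja, II.4.16, II.4.20]. Hence $\dim R_j\ge\sum_{i\le j}\dim k[D]_i$, which forces $\bar R=k[D]$.

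This ring is finitely generated, since it is obtained by taking invariants of a maximal unipotent subgroup and then of a torus [Gr]. The variety $D$ is a $T$-torsor over $H/B\times H/B^-$ with an ample associated line bundle. So $D$ is quasi-affine, and it is big in $\operatorname{Spec}k[D]$. It follows that $R$ is finitely generated and $s$ is prime. Since $R[1/s]=k[H][s^{\pm1}]$ is factorial, so is $R$.

(b) The morphism $s:\mathcal X\to\mathbb A^1$ is flat with smooth fibres, so $\mathcal X$ is smooth. Since $R\to k[D]$ is onto, multiplication by $s$ is injective on $H^1(\mathcal X,\mathcal O)$. This group vanishes after inverting $s$, so it is zero. The assertion about $\sigma$ follows from the definition of $R$.

(c) On $D$ we have $z_i=\Delta_i(h_1)\Delta_i(h_2^{-1})$. So $s\nmid z_i$, and $z_i$ is prime because $\Delta_i$ is. The given map is an isomorphism on every fibre over $\mathbb A^1$, hence an isomorphism. Finally, $H\times H$ is transitive on each fibre. ∎

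Write $\mathcal X_\psi$ when $\psi$ varies. The map $(g,s)\mapsto(Fg,s)$ extends to a $\mathbb G_m$-equivariant morphism $F:\mathcal X_\psi\to\mathcal X_{F\psi}$. It is finite and flat, as one sees on the cells in (c) and their translates. For $\delta\mid n$, the map $(g,s)\mapsto(F^ng,s^{q^n})$ likewise extends to the $q^n$-Frobenius map $\Phi_n:\mathcal X\to\mathcal X$.

### Degrees

For a finitely generated graded module $M$ over $A=R$ or $A=\bar R$, put $\operatorname{hs}(M)=\sum_j\dim M_j\,e^{-j\epsilon}$. At $\epsilon=0$ this has a pole of order $\dim\operatorname{Supp}M$, with positive leading coefficient. Define $\deg M$, relative to $A$, by
$$\operatorname{hs}(M)=\operatorname{hs}(A)\,\big(\operatorname{rk}M+\epsilon\deg M+O(\epsilon^2)\big).$$

Degree is additive in exact sequences and ignores codimension two. It is positive on $k[Z]$ for each invariant prime divisor $Z$, and $\deg M(a)=\deg M+a\operatorname{rk}M$. Comparison with a free submodule gives, for torsion-free $M$,
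$$\deg M=-j+\sum_Z\operatorname{ord}_Z(w)\deg k[Z],\tag{3.1}$$
where $w$ is any nonzero homogeneous rational section of $\det M$ of degree $j$.

Thus degree is defined for $\mathbb G_m$-equivariant vector bundles on big invariant open sets. It is additive under tensor products of line bundles. A line bundle with a nonzero invariant section has degree at least zero.

For $\nu\in X^*(T)$, let $\mathcal L(\nu)$ be the line bundle on $D$ whose sections are the functions on $H\times H$ with $f(y\cdot(ut,u^-t))=\nu(t)f(y)$. It is graded by the above action of $\mathbb G_m$ on $H\times H$.

**Lemma 3.2.** $\deg\mathcal L(\nu)=-\frac12\langle\nu,\psi\rangle$.

*Proof.* The divisors of $\Delta_i(h_1)$ and $\Delta_i(h_2^{-1})$ on $D$ add up to that of $z_i$. By (3.1), their degrees add up to $\langle\omega_i,\psi\rangle$.

The transpose anti-automorphism of $H$ fixes $T$ pointwise and exchanges $U$ and $U^-$. It induces a graded automorphism of $\bar R$ exchanging the two divisors, so they have equal degree. Since $\Delta_i(h_2^{-1})$ is an invariant section of $\mathcal L(-\omega_i)$, the lemma holds for $\nu=-\omega_i$. The general case follows by additivity. ∎

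## 4. The bundles attached to $\rho$

The Lang map $h\mapsto hF(h)^{-1}$ is a right $\Gamma$-torsor over $H$. Let $\mathcal P^{\mathrm{La}}$ be the $G$-torsor obtained from it through $\rho$. It has a tautological point $\mathbf t_h$ above $hF(h)^{-1}$, with $\mathbf t_{h\gamma}=\mathbf t_h\rho(\gamma)$. Since $F$ fixes $\Gamma$ pointwise, $\mathbf t_h\mapsto\mathbf t_{Fh}$ identifies $\mathcal P^{\mathrm{La}}$ with $F^*\mathcal P^{\mathrm{La}}$.

We regard points of $G$-torsors as *frames*, that is, as isomorphisms from $V$ to fibres of the associated vector bundle.

Define
$$\pi:H\times\mathbb A^1\to\mathcal X,\qquad\pi(h,s)=(h,Fh)\,\sigma(s).$$
For $s\ne0$, the first coordinate of $\pi(h,s)$ is the Lang image of $h\chi(s)$.

Let $\mathcal S\subset H\times\mathbb A^1$ be the stabilizer scheme of $\sigma$ for the action through $h\mapsto(h,Fh)$. Its fibre is $\chi(s)\Gamma\chi(s)^{-1}$ for $s\ne0$, and $U_FT^F$ for $s=0$. Thus $\pi$ is a quasi-finite map between smooth varieties of equal dimension, so it is flat. Consequently $\mathcal S$ is flat over $\mathbb A^1$.

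The image $\Omega$ of $\pi$ is big. Indeed, it contains $H\times\mathbb G_m$ and the dense open subset $D^\circ=H/U_FT^F$ of $D$.

**Lemma 4.1.** *The map $(\chi(s)\gamma\chi(s)^{-1},s)\mapsto\lambda(s)\rho(\gamma)\lambda(s)^{-1}$ extends to a homomorphism $\mathcal S\to G$. Its special fibre $\bar\rho$ satisfies*
$$\bar\rho(u)=1+\sum_{m\in I}b_m(u)\bar e_m\quad(u\in U_F),\qquad\bar\rho(T^F)\subset L .$$

*Proof.* By flatness, $\mathcal S$ is the closure of the curves indexed by $\gamma\in\Gamma$. Those with $\gamma\notin B$ are already closed and miss $s=0$. For $\gamma=ut\in B^F$, the map is
$$\Big(1+\sum_mb_m\big(\chi(s)u\chi(s)^{-1}\big)\,s^{-\langle\nu_m,\chi\rangle}\lambda(s)e_m\lambda(s)^{-1}\Big)\,\lambda(s)\rho(t)\lambda(s)^{-1}.$$
By Lemmas 2.2(a) and 2.3, this is regular on $\mathcal S$ near $s=0$ and has the stated value there. It is a $G$-valued homomorphism by density. ∎

The map $\pi:H\times\mathbb A^1\to\Omega$ is an $\mathcal S$-torsor. So Lemma 4.1 and flat descent give a $G$-torsor $\mathcal P^\chi$ on $\Omega$. It extends the pullback of $\mathcal P^{\mathrm{La}}$ to $H\times\mathbb G_m$, and $\pi^*\mathcal P^\chi$ is trivialized by frames $\mathbf p_{h,s}$ with
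$$\mathbf p_{h,s}=\mathbf t_{h\chi(s)}\lambda(s)^{-1}\qquad(s\neq0).$$
It is $\mathbb G_m$-equivariant: $a$ sends $\mathbf p_{h,s}$ to $\mathbf p_{h\chi(a)^{-1},as}\lambda(a)$.

Apply this construction to $F^n\chi$, and let $\mathcal P_n$ be the pullback of $\mathcal P^{F^n\chi}$ under $F^n:\mathcal X_\psi\to\mathcal X_{F^n\psi}$. It is a torsor on $\Omega$. Its frame at $(h,s)$ is the pullback of the frame at $(F^nh,s)$, and equals $\mathbf t_{h\chi(s)}\lambda_n(s)^{-1}$ for $s\ne0$.

For a finite-dimensional $G$-module $V'$, put $M_n(V')=H^0(\Omega,\mathcal P_n\times^GV')$. Since $\Omega$ is big, this is a finitely generated reflexive graded $R$-module. Its degree $j$ part consists of the $fs^j$ for which $f:H\to V'$ is a morphism,
$$f(h\gamma)=\rho(\gamma)^{-1}f(h),\quad\text{and}\quad s^j\lambda_n(s)f(h\chi(s))\text{ is regular on }H\times\mathbb A^1.\tag{4.1}$$

Write $M_n=M_n(V)$, and let $\mathcal E_n$ be the corresponding sheaf on $\mathcal X$. Flat pullback preserves reflexivity, and a reflexive sheaf is determined by its restriction to $\Omega$. So $\mathcal E_n$ is a pullback under $F^n$ on all of $\mathcal X$. Comparing frames also gives
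$$\mathcal E_n=\Phi_n^*\mathcal E_0\qquad(\delta\mid n).\tag{4.2}$$

The next lemma is where irreducibility is used.

**Lemma 4.2.** *Every graded submodule of $M_n$ has degree at most zero.*

*Proof.* We first show that $M_n(V')_j=0$ for $j<0$ and every $V'$. The functions satisfying (4.1) form a space stable under left translation by $H$. If it is nonzero, their values at $1$ form a nonzero $\Gamma$-stable subspace of $V'$. Choose a basis $f_1(1),\dots,f_r(1)$ of this subspace, and put $f=f_1\wedge\dots\wedge f_r$.

A homogeneous $G$-invariant of positive degree on $\bigwedge^rV'$, evaluated on $fs^{rj}$, gives an element of $M_n(k)=R$ of negative degree. This element is zero. So $f(1)$ is a nonzero unstable vector spanning a $\Gamma$-stable line. By Kempf [Ke, Theorem 3.4 and Corollary 3.5], the stabilizer of such a line in a semisimple group lies in a proper parabolic subgroup. This contradicts irreducibility.

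Now let $M\subset M_n$ have rank $r$. Since $R$ is factorial, $(\bigwedge^rM)^{**}\cong R(\deg M)$. This module embeds in $M_n(\bigwedge^rV)$, so $\deg M\le0$. ∎

## 5. The main inequality

**Proposition 5.1.** *For every $n\ge0$ there is $c_n\ge0$ with*
$$\operatorname{hs}(M_{n+1})-\operatorname{hs}(M_n)=\operatorname{hs}(R)\,\big(c_n\epsilon^2+O(\epsilon^3)\big).$$

On $D^\circ=H/U_FT^F$, the torsor $\mathcal P_{n+1}$ is associated with $\bar\rho\circ F^{n+1}$. This homomorphism kills $U_F$ and has image in $L$. So the frames $\mathbf p_h$ of $\mathcal P_{n+1}$ at $(h,0)$ generate a reduction over $D^\circ$ to the opposite parabolic subgroup $P^-=P_{-\lambda_*}$.

This reduction extends to a big invariant open set $D'\subset D$. Indeed, the reflexive sheaf $\mathcal E_{n+1}$ is locally free outside codimension three in $\mathcal X$. Its $G$-structure extends to the locally free locus, because $\mathrm{GL}(V)/G$ is affine and $\Omega$ is big. The reduction then extends over the codimension-one points of $D$, because $G/P^-$ is projective.

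We obtain a decreasing filtration of $\mathcal E_{n+1}|_{D'}$ by equivariant subbundles $\mathcal F^a$, given on $D^\circ$ by
$$\mathcal F^a=\mathbf p_h\,V_{\eta_n\le-a}.$$
Put $\mathrm{gr}^a=\mathcal F^a/\mathcal F^{a+1}$ and $\mathcal N_n=\bigotimes_a(\det\mathrm{gr}^a)^{a}$. The proposition follows from the next two lemmas.

**Lemma 5.2.** *We have $\operatorname{hs}(M_n)-\operatorname{hs}(M_{n+1})=\operatorname{hs}(R)(c\epsilon^2+O(\epsilon^3))$, where $c\le\deg\mathcal N_n+\frac12\|\eta_n\|^2$.*

*Proof.* The two modules agree after inverting $s$. Put $M^a=M_n\cap s^{-a}M_{n+1}$ and $\bar M=M_{n+1}/sM_{n+1}$. Then $M^a=s^{-a}M_{n+1}$ for $a\ll0$, and $M^a=M_n$ for $a\gg0$. Also $M^a/M^{a-1}$ embeds in $\bar M(a)$.

After the flat pullback $\pi$, the frame of $\mathcal P_{n+1}$ identifies $M_{n+1}$ with $V\otimes\mathcal O$ and $M_n$ with $\eta_n(s)(V\otimes\mathcal O)$. So $M^a/M^{a-1}$ equals $\mathcal F^a(a)$ on $D^\circ$. As $\mathcal F^a$ is a subbundle, $M^a/M^{a-1}$ is contained in $\mathcal F^a(a)$ on $D'$. It therefore has the same rank as $\mathcal F^a(a)$, and at most the same degree.

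For $a_0\ll0$,
$$\operatorname{hs}(M_n)-\operatorname{hs}(M_{n+1})=\sum_{a>a_0}\operatorname{hs}(M^a/M^{a-1})-\sum_{a_0<a\le0}\operatorname{hs}(\bar M(a)).$$
Divide by $\operatorname{hs}(\bar R)$ and put $r_b=\operatorname{rk}\mathrm{gr}^b$. The constant term is $\sum br_b$, which is zero since $G\subset\mathrm{SL}(V)$. The coefficient of $\epsilon$ is at most
$$\sum_b\Big(b\deg\mathrm{gr}^b+\tfrac12b(b+1)r_b\Big)=\deg\mathcal N_n+\tfrac12\|\eta_n\|^2 .$$
Finally, $\operatorname{hs}(\bar R)=(1-e^{-\epsilon})\operatorname{hs}(R)$. ∎

**Lemma 5.3.** $\deg\mathcal N_n\le-\frac12\|\eta_n\|^2$.

*Proof.* First let $n=0$. With $N$ and $\nu$ as in Lemma 2.4, we construct a nonzero invariant section of $\mathcal N_0^{-N}\otimes\mathcal L(\nu)$ on $D'$.

*Step 1: differential operators.* Pull everything back to the preimage $\tilde D\subset H\times H$ of $D'$. The composite $\tilde D\to D\xrightarrow{F}D$ is invariant under right multiplication by $1\times U_F$, and $\mathcal E_1$ is a pullback under $F$. So the fibres of $\mathcal E_1$ at $y$ and at $yu:=y\cdot(1,u)$ are canonically identified, for any scheme-valued point $u$ of $U_F$. For a local section $w$ on $\tilde D$, the formula
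$$w(yu)=w(y)+\sum_{m\in I}b_m(u)\,(\partial_mw)(y)$$
therefore defines regular local sections $\partial_mw$.

*Step 2: calculation over $D^\circ$.* A closed point above $D^\circ$ has the form $y=(h\kappa_1,F(h)\kappa_2)$, with $(\kappa_1,\kappa_2)\in K$ and $\kappa_2=u^-t$. We claim that for every local section $w$ of $\mathcal F^a$,
$$\mathbf p_h^{-1}(\partial_mw)(y)\equiv\nu_m(t)\,\bar e_m\,\mathbf p_h^{-1}w(y)\pmod{V_{\eta<n_m-a}}.\tag{5.1}$$

Let $u$ be the universal point of $U_F$. Factor $\kappa_2u\kappa_2^{-1}=u't'u''$ in $UTU^-$. All three factors are killed by $F$. After a faithfully flat extension of $k[U_F]$, choose a point $v$ of $U$ with $F(v)=u'$, and put $h'=hvt'^{-1}$. Then $Fh'=F(h)u'$, and
$$yu=(h',Fh')\,(t'v^{-1},t'u'')\,(\kappa_1,\kappa_2).$$
The last two factors lie in $K$. So the fibre of $\mathcal F^a$ at $yu$ is $\mathbf p_{h'}V_{\eta\le-a}$.

The frames $\mathbf p_h$ and $\mathbf p_{h'}$ are pulled back from the frames of $\mathcal P^{F\chi}$ at $F(h)$ and $F(h)u'$. By Lemma 4.1 for $F\chi$, the canonical identification gives $\mathbf p_{h'}=\mathbf p_h\bar\rho(u')$. Hence
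$$\mathbf p_h^{-1}w(yu)=\Big(1+\sum_mb_m(u')\bar e_m\Big)w_0(u),\qquad w_0\in V_{\eta\le-a}\otimes k[U_F],\tag{5.2}$$
with $w_0(1)=\mathbf p_h^{-1}w(y)$.

Grade $k[U_F]$ by $\psi$-weight, so that $b_m$ has degree $n_m>0$. The element $u'$ is the $U$-component of $u^-\cdot tut^{-1}$. Taking the $U$-component of a product is a $T$-equivariant map $U^-\times U_F\to U_F$, and it is the identity on $1\times U_F$. Functions on $U^-$ that vanish at $1$ have negative $\psi$-weights. It follows that
$$b_m(u')=\nu_m(t)\,b_m(u)+(\text{terms of degree}>n_m).$$

Now take the coefficient of $b_m(u)$ in (5.2). An operator $\bar e_{m'}$ can contribute only if $n_{m'}\le n_m$. The identity and the operators with $n_{m'}<n_m$ contribute elements of $V_{\eta<n_m-a}$. The only other contribution is $\nu_m(t)\bar e_mw_0(1)$. This proves (5.1).

*Step 3: the section.* By (5.1), over $D^\circ$ the operator $\partial_m$ maps $\mathcal F^a$ into $\mathcal F^{a-n_m}$ and induces an $\mathcal O$-linear map
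$$\theta_m:\mathrm{gr}^a\to\mathrm{gr}^{a-n_m}.$$
Both assertions hold on all of $\tilde D$ by density, since the $\mathcal F^a$ are subbundles.

The $P^-$-reduction induces an $L$-torsor, and $\theta=(\theta_m)$ is a regular section of the bundle associated with $\mathcal W$. The line bundle associated with $\eta^\vee$ is $\mathcal N_0^{-1}$. So $J(\theta)$ is a regular section of $\mathcal N_0^{-N}$ on $\tilde D$.

By (5.1), its value at $y$ in the frame $\mathbf p_h$ is $\nu(t)J(\bar e)\ne0$. It therefore defines a nonzero section of $\mathcal N_0^{-N}\otimes\mathcal L(\nu)$ on $D'$. This section is $\mathbb G_m$-invariant, because the action of $\mathbb G_m$ on $H\times H$ commutes with that of $1\times U_F$ and preserves all the other data. Lemmas 3.2 and 2.4 now give
$$0\le-N\deg\mathcal N_0-\tfrac12\langle\nu,\psi\rangle=-N\big(\deg\mathcal N_0+\tfrac12\|\eta\|^2\big).$$

*Step 4: general $n$.* Construct the section for $F^n\chi$ in place of $\chi$, with its own $N$ and $\nu$. Pull it back along the finite flat equivariant map $F^n$. The result is a nonzero invariant section of $\mathcal N_n^{-N}\otimes\mathcal L(\nu\circ F^n)$ on a big open subset of $D$. Since $\langle\nu\circ F^n,\psi\rangle=\langle\nu,F^n\psi\rangle=N\|\eta_n\|^2$, the same calculation applies. ∎

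## 6. The bundle is trivial

We use the following case of Langer's boundedness theorem.

**Theorem** [La, Theorem 4.4]. *Fix $d\ge2$ and a constant $C$. The reflexive sheaves on $\mathbb P^d_k$ whose rank, $|c_1|$ and maximal slope $\mu_{\max}$ are at most $C$, and which have $\mathrm{ch}_2\ge-C$, form a bounded family. In particular, a single twist makes all of them globally generated.*

**Proposition 6.1.** *There is $j_0$ such that, for every $n$, $(M_n)_{j_0}$ generates a submodule of $M_n$ of full rank.*

*Proof.* Choose a Noether normalization $R'=k[y_0,\dots,y_d]\subset R$, with the $y_i$ homogeneous of a common degree $\ell$. Here $d=\dim H\ge3$.

For a finitely generated torsion-free graded $R$-module $M$ and $0\le j<\ell$, let $\mathcal G_j(M)$ be the sheaf on $\mathbb P^d$ associated with $\bigoplus_iM_{\ell i+j}$. Put $\mathcal G(M)=\bigoplus_j\mathcal G_j(M)$. A free resolution over $R'$ gives
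$$\frac{\operatorname{hs}(M)}{\operatorname{hs}(R')}=\sum_{j=0}^{\ell-1}e^{-j\epsilon}\Big(\operatorname{rk}\mathcal G_j+\ell\epsilon\,c_1(\mathcal G_j)+\ell^2\epsilon^2\,\mathrm{ch}_2(\mathcal G_j)\Big)+O(\epsilon^3).\tag{6.1}$$
In particular, the slope of $\mathcal G(M)$ differs from $\deg M/(\ell\operatorname{rk}M)$ by an amount bounded independently of $M$.

The sheaves $\mathcal G_j(M_n)$ are reflexive and have bounded rank. Let $\mathcal G'$ be the maximal destabilizing subsheaf of one of them. Let $M\subset M_n$ be the $R$-submodule generated by the corresponding $R'$-submodule. Then $\mathcal G(M)$ is a torsion-free quotient of a sum of semistable sheaves $\mathcal G'(-a)$, with $0\le a\le a_1$. The constant $a_1$ depends only on the degrees of generators of $R$ over $R'$. So $\mu(\mathcal G')\le\mu(\mathcal G(M))+a_1$, which is bounded above by Lemma 4.2.

Thus the maximal slopes of the $\mathcal G_j(M_n)$, and hence their first Chern classes, are bounded above. By Proposition 5.1, the coefficient of $\epsilon$ in (6.1) for $M=M_n$ is independent of $n$. So the first Chern classes are also bounded below. By the same proposition, the coefficient of $\epsilon^2$ is nondecreasing in $n$. So $\mathrm{ch}_2(\mathcal G(M_n))$ is bounded below.

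Langer's theorem now applies to the $\mathcal G(M_n)$. A reflexive graded $R'$-module is the module of twisted sections of its sheaf. Hence $M_n$ is generically generated in degrees bounded independently of $n$. Multiplying by powers of $s$ puts the generators in a single degree. ∎

**Proposition 6.2.** *Let $W=(M_0)_0$. Then $W\otimes\mathcal O_{\mathcal X}\to\mathcal E_0$ is an isomorphism.*

*Proof.* A maximal $R$-independent subset of $W$ spans a free submodule of degree zero. By Lemma 4.2, it agrees with its saturation in codimension one. Being reflexive, it is saturated, so it contains $W$. Thus $W\otimes R\to M_0$ is injective with torsion-free cokernel.

Let $\mathcal Q$ be the sheaf of this cokernel on $\mathcal X$. Then $\mathcal Q^{**}$ has no nonzero section of negative degree. Indeed, the preimage in $M_0$ of the submodule generated by such a section would have positive degree.

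Suppose $\mathcal Q\ne0$. There are finitely many monomials of degree $j_0$ in $s$ and the $z_i$. Choose $n$ divisible by $\delta$ such that $q^n$ exceeds both $j_0$ and the vanishing order of each of these monomials at every point of $\mathcal X$. Write $\Phi=\Phi_n$.

By (4.2) and Proposition 6.1, $\Phi^*\mathcal Q$ has nonzero sections of degree $j_0$. The kernel of $F^n$ on $B^-\times U$ acts on the space of these sections, since $\Phi$ is invariant under it. This group scheme is trigonalizable, so there is an eigenvector $w$.

On $\mathcal X^\circ=U^-\times T\times U\times\mathbb A^1$, the sections invariant under the kernel of $F^n$ on $U^-\times U$ form, by descent, the direct sum
$$\bigoplus_{\mu,j}z^\mu s^j\cdot\{\Phi^*w':w'\in\mathcal Q(\mathcal X^\circ)\},\qquad z^\mu=\prod z_i^{\mu_i},\quad0\le\mu_i,j<q^n .$$
The character of $w$ singles out one $\mu$, and its degree then singles out one $j$. So
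$$w=z^\mu s^j\,\Phi^*w'$$
for a nonzero homogeneous $w'\in\mathcal Q(\mathcal X^\circ)$.

The order of $\Phi^*w'$ along $z_i=0$ is $q^n$ times that of $w'$, and it is at least $-\mu_i>-q^n$. So $w'$ has no poles, and it is a global section of $\mathcal Q^{**}$. Its degree is therefore nonnegative. Since
$$j_0=\deg(z^\mu s^j)+q^n\deg w'$$
and $q^n>j_0$, the section $w'$ has degree zero and $z^\mu s^j$ has degree $j_0$.

Let $\mathcal I$ be the annihilator of the class of $w'$ in $\mathcal Q^{**}/\mathcal Q$. Since $\Phi$ is flat and $w$ is a section of $\Phi^*\mathcal Q$, we have $z^\mu s^j\in\Phi^*\mathcal I$. If $\mathcal I\ne\mathcal O$, this monomial vanishes to order at least $q^n$ at some point, contrary to the choice of $n$. So $w'$ is a section of $\mathcal Q$.

Since $H^1(\mathcal X,\mathcal O)=0$, the section $w'$ lifts to $(M_0)_0=W$. But $W$ maps to zero in $\mathcal Q$. This contradiction shows that $\mathcal Q=0$. ∎

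## 7. Proofs of Theorems A and B

**Existence.** View $W$ as a space of functions $H\to V$, by (4.1). By Proposition 6.2, evaluation at $1$ is an isomorphism $W\to V$. Transport the left translation action of $H$ on $W$ to a rational representation $\phi:H\to\mathrm{GL}(V)$. Then $f(h)=\phi(h)^{-1}f(1)$ for $f\in W$, so $\phi|_\Gamma=\rho$. Proposition 6.2 also shows that
$$(h,s)\longmapsto\lambda(s)\,\phi(h\chi(s))^{-1}\tag{7.1}$$
extends to a morphism $H\times\mathbb A^1\to\mathrm{GL}(V)$.

Let $c\in k[\mathrm{GL}(V)]$ be left $G$-invariant. The function $h\mapsto c(\phi(h)^{-1})$ is right $\Gamma$-invariant. By (7.1) it lies in $M_0(k)_0=R_0=k$, so it is constant. Since $G\backslash\mathrm{GL}(V)$ is affine, $\phi(H)\subset G$. Thus $\phi$ is an extension of $\rho$.

**Minimality and uniqueness.** By Lemma 2.2(b), every extension $\phi'$ has $\|\phi'\circ x_*\|\ge\|\lambda_*\|$. We show that equality is attained.

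By (7.1), $\lambda(s)$ and $\phi(\chi(s))$ have the same elementary divisors, so $\|\phi\circ\chi\|=\|\Lambda\chi\|$. Carry out the construction for a sequence $\chi_i$ with $\chi_i/a_i\to x_*$, for suitable scalars $a_i>0$. This gives extensions $\phi_i$ with $\|\phi_i\circ\chi_i\|/a_i\to\|\lambda_*\|$. Since $x_*$ is strictly dominant, the dominant weights of the $\phi_i$ on $V$ lie in a finite set. Along a subsequence the multiset of weights is constant, and then $\|\phi_i\circ x_*\|=\|\lambda_*\|$.

Now let $\phi'$ be any extension with $\|\phi'\circ x_*\|=\|\lambda_*\|$. By Lemma 2.2, $\phi'\circ x_*=g\lambda_*g^{-1}$ for some $g\in P$. Both $\phi'|_{Y_0}$ and $g\Lambda g^{-1}$ grade $V$ by rational linear forms on $Y_0$. By $(*)$ these gradings coincide, so $\phi'\circ\chi=g\lambda g^{-1}$. Hence
$$\lambda(s)\phi'(h\chi(s))^{-1}=\lambda(s)g\lambda(s)^{-1}\cdot g^{-1}\phi'(h)^{-1}$$
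is regular at $s=0$. The functions $h\mapsto\phi'(h)^{-1}v$ therefore lie in $W$, and $\phi'=\phi$.

**The kernel of $F$.** We may now take $\lambda_*=\phi\circ x_*$ and $\Lambda=\phi|_{Y_0}$. The homomorphism of Lemma 4.1 is then the restriction of $\phi$, so $\phi=1+\sum b_m\bar e_m$ on $U_F$.

Suppose $\phi(\ker F)$ lies in a proper parabolic subgroup. The conjugates of that subgroup which contain $\phi(\ker F)$ form a closed $H$-stable subset of a flag variety. So one of them contains $\phi(B^-)$. Write it as $P_\xi$, with $\xi$ commuting with $\phi(T)$. Lemma 2.3(c) gives $(\lambda_*,\xi)\ge0$.

Consider the line $\bigotimes_a\det V_{\xi\ge a}$ in a tensor product of exterior powers of $V$, where $a$ runs over the integers from the least to the greatest weight of $\xi$. Its stabilizer is $P_\xi$, and its $\lambda_*$-weight is $(\lambda_*,\xi)\geq 0$. But a $B^-$-stable line in an $H$-module has antidominant weight. So its weight is zero, and $H$ fixes it. Thus $\rho(\Gamma)\subset P_\xi$, a contradiction. This proves Theorem B. ∎

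**Proof of Theorem A.** Choose a Levi subgroup $G_1$ of $G$ that is minimal subject to containing $\rho(\Gamma)$. By complete reducibility, $\rho$ is $G_1$-irreducible [BMR, Corollary 3.5]. The group $\Gamma$ is generated by its unipotent elements [St2, Theorem 12.4], so $\rho(\Gamma)\subset[G_1,G_1]$. Apply Theorem B to this semisimple group. ∎

## 8. Maximal subgroups

**Proof of Theorem D.** For $G_2$ the result follows from the work of Cooperstein and Kleidman; see [Cr1, Chapter 3]. For $F_4$ and $E_6$ it is [Cr2, Theorem 1.2]. So let $G$ have type $E_7$ or $E_8$, and let $S$ be the simple subgroup.

If $S$ is not $G$-completely reducible, it is strongly imprimitive by a result of Liebeck, Martin and Shalev; see [Cr2, Lemma 3.6]. If $S$ lies in a proper Levi subgroup, then $S\,C_G(S)^\circ$ is a suitable overgroup. We may therefore assume that $S$ is $G$-irreducible.

*Case 1: $S\cong\Gamma/Z(\Gamma)$, where $\Gamma=H_0^{F_0}$.* Realize $\Gamma$ as $H^F$ by (1.1). For a surjection $\rho:\Gamma\to S$, let $\phi_\rho$ be the minimal extension of Theorem B, and put $\bar S=\phi_\rho(H)$. This is a connected positive-dimensional subgroup containing $S$. It is proper, since $H_0$ and $G$ have different types.

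We claim that $\bar S$ does not depend on $\rho$. Every automorphism of $\Gamma/Z(\Gamma)$ is a product of inner-diagonal automorphisms, powers of $\varphi$ and, if $\tau=1$, pinned graph automorphisms [GLS, Theorem 2.5.1]. Each is induced by an algebraic automorphism $\alpha$ of $H$ commuting with $F$. For $\varphi$, take
$$\alpha(h_1,\dots,h_f)=(h_2,\dots,h_f,\tau^{-1}h_1).$$
For the others, take the evident automorphism acting factor by factor. In all cases $\alpha\circ x_*$ is conjugate to $x_*$. By uniqueness $\phi_{\rho\alpha}=\phi_\rho\alpha$, which proves the claim.

An element $\vartheta\in\mathrm{Aut}^+(G)$ is semilinear with respect to an automorphism $\iota$ of $k$, and it preserves the norm on cocharacters. The data $H,F,T,B$ are defined over $\mathbb F_p$. So $\phi\mapsto\vartheta\phi\iota^{-1}$ is a bijection from the extensions of $\rho$ to those of $\vartheta\rho\iota^{-1}$, and it preserves $\|\phi\circ x_*\|$. If $\vartheta$ normalizes $S$, the claim shows that it normalizes $\bar S$. Thus $S$ is strongly imprimitive.

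*Case 2: $S$ is one of $\mathrm{Sp}_4(2)'$, $G_2(2)'$, ${}^2G_2(3)'$, ${}^2F_4(2)'$.* These are the remaining simple groups of Lie type. By [Cr2, Theorems 1.1 and 1.2], in the strong form stated there, only $S=\mathrm{Sp}_4(2)'\cong\mathrm{Alt}(6)$ in $E_8$ with $p=2$ is left. By [Cr2, Proposition 8.3(i)], either $S$ fixes a nonzero vector of $\mathfrak g=\operatorname{Lie}G$, or its composition factors on $\mathfrak g$ are
$$8_1^6,\ 8_2^6,\ 4_1^{16},\ 4_2^{16},\ 1^{24}.$$

Suppose $\mathfrak g^S\neq0$. By irreducibility and Kempf's theorem, this restricted subalgebra has no nonzero nilpotent element. So it is toral, and its centralizer in $G$ contains a maximal torus. That centralizer is proper, contains $S$, and is stable under $N_{\mathrm{Aut}^+(G)}(S)$, as required.

It remains to exclude the displayed factors. On the two classes of elements of order $3$, the Brauer characters of $4_1$, $4_2$ and $8_i$ take the values $(1,-2)$, $(-2,1)$ and $(-1,-1)$. So every element of order $3$ in $S$ has trace $-4$ on $\mathfrak g$. Its centralizer has dimension $80$, and is connected of type $A_8$. A Sylow $3$-subgroup $\langle x,y\rangle\cong3^2$ of $S$ then has a fixed space on $\mathfrak g$ of dimension $(248-8\cdot4)/9=24$.

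On the other hand, $y$ lies in a maximal torus of $C_G(x)$, and every root of $A_8$ takes a cube root of unity on $y$. So the centralizer of $y$ in $C_G(x)$ has dimension $a^2+b^2+c^2-1$, for some integers with $a+b+c=9$. This is at least $26$, a contradiction. ∎

**Proof of Corollary E.** The deduction of part 1 from Theorem D is given in [Cr1, Chapter 3], where the conjecture is stated. For part 2, by [Cr3, Theorem 1.1] the only further candidate in characteristic $2$ is an almost simple group with socle $\mathrm{PSL}_2(8)$ that does not arise from a positive-dimensional subgroup. Part 1 excludes it. ∎
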